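# Random-Edge is exponential

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Random-Edge simplex rule moves along a uniformly random improving edge. We construct linear programs over combinatorial $d$-cubes on which it makes $2^{\Omega(d)}$ pivots with overwhelming probability. This is optimal up to the constant in the exponent. With coefficients of polynomial bit length we obtain $2^{\Omega(d/\log d)}$. The best previous lower bounds were $2^{\Omega(d^{1/4})}$ for linear programs and $2^{\Omega(\sqrt{d\log d})}$ for abstract cube orientations.

## 1. Introduction

Gärtner, Henk and Ziegler [GHZ] studied Random-Edge on the Klee–Minty cube. Balogh and Pemantle [BP] showed that it takes $\Theta(d^2)$ expected steps there from a random start. The question behind both papers is how slow Random-Edge can be in the worst case. The best results known to us are the following.

- **Linear programs.** Friedmann, Hansen and Zwick [FHZ] proved a lower bound of $2^{\Omega(d^{1/4})}$ for programs with $O(d)$ variables and constraints.
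- **Abstract cubes.** For acyclic unique sink orientations (AUSOs) of the $d$-cube, which need not come from linear programs, Matoušek and Szabó [MS] proved $2^{\Omega(d^{1/3})}$. Hansen and Zwick [HZ16] improved this to $2^{\Omega(\sqrt{d\log d})}$ and wrote that going further "seems to require radically new techniques".
- **Upper bounds.** On every AUSO, Random-Edge takes $O(1.8^d)$ expected steps [HPZ], while Random-Facet takes $2^{O(\sqrt d)}$ (see [G] and the recent improvement [HZ26]).

We show that Random-Edge has no subexponential upper bound, even on linear programs.

**Theorem 1.** There is $c>0$ such that for every large $d$ there are a rational polytope combinatorially equivalent to the $d$-cube, a linear objective with distinct values at the vertices, and a starting vertex from which Random-Edge makes at least $2^{cd}$ pivots with probability at least $1-2^{-cd}$. The encoding length is $2^{O(d)}$.

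**Theorem 2.** The same holds with encoding length polynomial in $d$, and with $cd/\log d$ in place of $cd$.

A cube has $2^d$ vertices. So the worst case of Random-Edge on cubes, geometric or abstract, is $2^{\Theta(d)}$. We do not know whether the logarithm in Theorem 2 can be removed.

**Method.** We make Random-Edge simulate an $n$-bit counter, with failure probability $e^{-\Omega(n)}$ per increment. Protecting each bit separately would cost order $n$ dimensions per bit. Instead we store the whole counter in an error-correcting code.

Section 4 shows that it suffices to build a *memory* that holds a codeword for time $O(n)$. Section 6 builds one in $O(n)$ dimensions. Its error correction is driven by the rapid oscillations of the Klee–Minty chain of [BP], for which Section 5 proves a large-deviation estimate. Theorem 2 then uses small instances of Theorem 1 as storage cells.

**Borrowed ideas.** Counters and delay lanes go back to Friedmann's constructions (see [FHZ]). Keeping a walk from converging by repeatedly changing its target is the idea of [MS]. Refreshing unreliable storage with a low-density parity-check code is due to Taylor [T]; see [SS, CV] for the use of expansion. The two-rail recursion with doubly exponential coefficients in Section 6.2 resembles that of [ABGJ].

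## 2. Gate systems

### 2.1 Systems and linear programs

A *system* has $d$ gates, $d$ real variables $v$, and possibly some parameters. A *form* is an affine function of the variables and parameters. Gate $i$ has two forms $r_{i,0},r_{i,1}$, called its *slacks*. A *state* $z\in\{0,1\}^d$ selects the equations $r_{i,z_i}=0$. We require that they always have a unique solution $v(z)$.

The *margin* of gate $i$ is the value of its unselected slack at $v(z)$. The gate is *improving* if its margin is negative and *tied* if it is zero. It *prefers* $b$ if either $z_i=b$ and the margin is positive, or $z_i\ne b$ and the margin is negative.

In a *run*, each gate has an independent Poisson clock of rate 1. When its clock rings, a gate switches if its margin is negative and stays if its margin is positive. Ties may be resolved by any non-anticipating rule.

In state $z$, every form $F$ has a unique expansion
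$$F(v)=F(v(z))-\sum_i\varphi_i(z)\,r_{i,z_i}(v).\tag{1}$$
The *fluxes* $\varphi_i(z)$ do not depend on the parameters. Call $F$ *monotone* if all its fluxes are nonnegative in all states, and *strictly monotone* if they are all positive.

Let $z'$ be $z$ with gate $i$ switched. Evaluating the expansion for $z'$ at $v(z)$ gives
$$F(v(z'))-F(v(z))=\varphi_i(z')\cdot(\text{margin of }i\text{ in }z).\tag{2}$$
In particular, monotone forms never increase during a run with fixed parameters.

**Lemma 3.** Suppose a system has one parameter $\lambda$ and a strictly monotone form $\Phi$ whose value in each state is strictly increasing in $\lambda$. Let $\lambda(z)$ be the zero of this value. Then there is a combinatorial $d$-cube, with vertices labelled by the states, and a linear objective equal to $\lambda(z)$ at vertex $z$. Switching a gate raises the objective if its margin at $\lambda=\lambda(z)$ is negative, and lowers it if that margin is positive.

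*Proof.* Let $Q$ be the set of $\varphi\in\mathbb R^{2d}_{\ge0}$ for which $\Phi+\sum\varphi_{i,b}r_{i,b}$ does not depend on $v$. This condition consists of $d$ linear equations.

By (1), each state is a nondegenerate feasible basis. Its vertex has exactly $d$ edges, and these lead to the $d$ neighbouring states. The graph of a pointed polyhedron is connected, so $Q$ has no other vertices and no unbounded edges. Vertex $z$ lies on exactly the facets $\varphi_{i,1-z_i}=0$. Hence $Q$ is a combinatorial cube.

On $Q$, write $\Phi+\sum\varphi_{i,b}r_{i,b}=N(\varphi)+\lambda D(\varphi)$ with $N,D$ affine. We have $D>0$ at the vertices, hence on $Q$. The projective map $\varphi\mapsto(\varphi,1)/D(\varphi)$ preserves the face structure and makes the objective $-N/D$ linear. The last assertion is (2) at $\lambda=\lambda(z)$. ∎

### 2.2 Loading and positive networks

A system is *homogeneous* if it has one parameter $u$, its *unit*, and its slacks are linear in $(v,u)$. For $u>0$ the signs of its margins do not depend on $u$. For $u=0$ every gate is tied, so an arbitrarily weak signal can steer it.

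Such a system is *loadable in $h$ layers* if there are weights $\kappa_i>0$ and an ordered partition of the gates into $h$ layers with the following property. Given any target state $z^*$, set $u=0$ and add $\kappa_i$ to each slack $r_{i,1-z_i^*}$. Then each gate prefers its target whenever all earlier layers are on target.

We will use the following waiting bound. Suppose there are $h$ layers of at most $N$ gates each, and every gate prefers a fixed target whenever the earlier layers are on target. Then
$$\Pr(\text{not all gates are on target by time }4n)\le(2N)^he^{-2n}.\tag{3}$$
Indeed, the time $\tau$ for one layer is at most a maximum of $N$ unit exponentials, so $\mathbb Ee^{\tau/2}\le2N$. Now apply Markov's inequality to the total time.

A *min-gate* has its own variable $v_i$, two forms $f_{i,0},f_{i,1}$ called *options*, and slacks $f_{i,b}-v_i$. Its variable equals the selected option, and it prefers the smaller option.

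A *positive network* over a possibly empty system is a family of new min-gates satisfying two conditions.

- Each option is a nonnegative combination of the new variables and of *inputs*, which are monotone forms of the old system. Constants and parameters are allowed as inputs.
- There are weights $\kappa_i>0$ such that each option of gate $i$ is at most $\kappa_i/4$ when the new variables are replaced by their weights and the inputs by 0.

An acyclic family always has such weights.

**Lemma 4.** Adding a positive network to a system gives a system, and the following hold.

1. The new variables are monotone, and are nonnegative when the inputs are. If $\Psi$ was strictly monotone, then $\Psi$ plus the sum of the new variables is strictly monotone.
2. Suppose the old system is homogeneous and loadable in $h$ layers, and the inputs are linear in its variables and unit. Then the new system is loadable in $h+1$ layers.

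*Proof.* In a fixed state, the new variables satisfy
$$v=Av+(\text{input terms})-(\text{selected slacks}),$$
where $A\ge0$ and $A\kappa\le\kappa/4$. So $(I-A)^{-1}=\sum_t A^t\ge I$ entrywise. This gives unique solvability and part 1.

For part 2, make the new gates the last layer. Scale up their weights until, in every state and for every target, the inputs contribute at most $\kappa_i/20$ in absolute value to each option of gate $i$. During loading, $M=\max|v_i|/\kappa_i$ satisfies $M\le M/4+1/20+1$, so $M\le1.4$. Each option, without its added penalty, therefore has absolute value at most $0.4\kappa_i$. The penalty $\kappa_i$ decides the comparison. ∎

## 3. Codes and memories

Let $n$ be a large multiple of 5, and let $m=2n$.

**Lemma 5.** There is an absolute $\delta>0$ and there are five partitions of $[m]$ into 10-element sets, called *checks*, such that every nonempty $S\subseteq[m]$ with $|S|\le\delta m$ meets some check in exactly one element.

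*Proof.* Choose the partitions independently and uniformly, and let $|S|=t$. If no block of a given partition meets $S$ exactly once, then $\lfloor t/2\rfloor$ blocks cover $S$. This has probability at most
$$\binom{m/10}{\lfloor t/2\rfloor}(5t/m)^t\le(5et/m)^{t/2}.$$
The union bound $\sum_{1\le t\le\delta m}(em/t)^t(5et/m)^{5t/2}$ is below 1 for small $\delta$. ∎

There are $n$ checks. So we may fix an $n$-dimensional binary linear code whose words have even parity on every check. Order the coordinates so that the first $n$ determine the codeword. Define the *level* of $y\in\mathbb R^m$ by
$$\ell(y)=\sum_{i=1}^n2^{i-1}(1-y_i).$$
For $0\le k<2^n$, let $x^k$ be the codeword of level $k$.

**Definition.** A *memory* is a homogeneous system with $\mathrm{poly}(n)$ gates, together with linear forms $p_1,\dots,p_m$ and a state $z(x)$ for each codeword $x$, such that:

- **(M1)** It has a strictly monotone form. Each $p_i$ is monotone, and is nonnegative in every state when $u=1$.
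- **(M2)** It is loadable in $O(\log n)$ layers, and $x\mapsto z(x)$ is the restriction of a real affine map.
- **(M3)** In any run from $z(x)$ with $u=1$, the following holds throughout $[0,400n]$ with probability $1-e^{-\Omega(n)}$: for all $i$, $p_i=0$ if $x_i=0$, and $p_i>4$ if $x_i=1$.

**Proposition 6.** A memory with $M$ gates yields a linear program over a combinatorial cube of dimension $O(M+n)$, with distinct objective values at the vertices, on which Random-Edge makes $2^{\Omega(n)}$ pivots from some vertex with probability $1-2^{-\Omega(n)}$. Its encoding length is polynomial in $n$ and the length of the memory's data.

## 4. Proof of Proposition 6

Four registers take turns holding the counter. Their indices are read modulo 4.

### 4.1 The ideal system

A *lane* of length $L$ with unit $u$ consists of min-gates $v_1,\dots,v_L$. Gate $i$ has options $2^{n+3}u$ (*open*) and $2v_{i-1}$ (*closed*), where $v_0=0$. The lane's output is $v_L$. A lane is an acyclic positive network, so it is loadable in one layer. It is *fresh* if all gates are open and *finished* if all are closed.

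Run a fresh lane with $u>0$. The first open gate is improving, and all other margins are positive. So the lane finishes after a sum of $L$ unit exponentials. Its output is $2^{n+3}u$ before that time and 0 afterwards.

Register $R_j$ has a variable $a_j$. Put
$$u_j=a_j+\tfrac14(a_{j-1}+a_{j+1}),\qquad u'_j=a_j+\tfrac14(a_{j-1}+a_{j-2}).$$
The register contains:

- a copy of the memory, with unit $u_j$;
- $m$ *readouts*, which are min-gates with options $1$ and $p_i$, whose variables form a vector $y^{(j)}$;
- a *timer*, which is a lane of length $100n$ with unit $u_j$ and output $T_j$;
- a *guard*, which is a lane of length $200n$ with unit $u'_j$ and output $G_j$;
- a *main gate*, with slacks
$$a_j\quad(\textit{off}),\qquad a_j+\lambda-\ell(y^{(j)})+T_j+G_j\quad(\textit{on});$$
- an *incrementer*, described next.

A *rectifier* of a form $F$ is a gate with a variable $f$ and slacks $f$ and $f-F$. When $F\neq0$, it prefers the position that gives $f=\max(0,F)$.

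Let $g^i$ be the codeword beginning with $1^i0^{n-i}$. If the first 1 of $x^k$ is in position $i\le n$, then $x^{k+1}=x^k\oplus g^i$. The incrementer of $R_j$ reads $y=y^{(j-1)}$ and has two layers.

- For $i\le n$, the variable $f_i$ rectifies $2y_i-1-2\sum_{l<i}y_l$. Put $\Delta=\sum_if_ig^i$.
- For $i\le m$, the variable $f'_i$ rectifies $2y_i+2\Delta_i-3$.

Its output is $\hat y^{(j)}=y+\Delta-2f'$. If $y=x^k$ with $k<2^n-1$, the two layers settle in order, without ties, and the output becomes $x^{k+1}$.

Call this the *ideal system*, and put $\Phi_0=1-\sum_ja_j$.

**Lemma 7.** Every state of the ideal system has a unique solution. If all $w_j$ are close enough to 1, then $-\sum w_ja_j$ is monotone and has positive flux on the main gates. The value of $\Phi_0$ is nondecreasing in $\lambda$, and strictly increasing if some main gate is on.

*Proof.* Fix a state. The $a_j$ determine all other variables. By (M1) and Lemma 4,
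$$-\ell(y^{(j)})+T_j+G_j=c_j+P_ju_j+P'_ju'_j-S_j,$$
where $c_j$ is a constant, $P_j,P_j'\ge0$, and $S_j$ is a nonnegative combination of selected slacks.

Let $r_j$ be the selected slack of main gate $j$. Then
$$((I+B)a)_j=\begin{cases}r_j&\text{if it is off},\\[2pt] \dfrac{r_j+S_j-\lambda-c_j}{1+P_j+P'_j}&\text{if it is on},\end{cases}$$
where $B$ is a $4\times4$ matrix with zero diagonal and entries in $[0,\frac14]$. Hence $I+B$ is invertible.

The contraction $\psi\mapsto\mathbf 1-B^{\mathsf T}\psi$ maps $[0,1]^4$ into $[\frac14,1]^4$. So $\mathbf 1^{\mathsf T}(I+B)^{-1}$ is a positive vector, and so is $w^{\mathsf T}(I+B)^{-1}$ for $w$ near $\mathbf 1$. Multiplying the display by these vectors proves the remaining claims. ∎

### 4.2 The actual system

Let $\eta>0$ be small. Give each memory or lane gate $i$ of $R_j$ a target $\zeta_i$. For the memory, $\zeta=z(\hat y^{(j)})$, using the affine map of (M2). For the lanes, $\zeta$ is the fresh state. With $\kappa_i$ the loading weights,

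$$\text{add }\ \eta^5\kappa_i\zeta_i\ \text{ to }r_{i,0},\qquad\text{and add }\ \eta^5\kappa_i(1-\zeta_i)\ \text{ to }r_{i,1}.$$

This is the *actual system*.

By (M1) and Lemma 4 there is a form $\Psi$ that is strictly monotone for all memory, readout and lane gates of the ideal system, with the $a_j$ regarded as parameters. Define
$$\Phi=\Phi_0-\eta(2^n-\lambda)+\eta^2\Psi-\eta^3\sum f-\eta^4\sum f',$$
where the last two sums run over all incrementers.

We check the hypotheses of Lemma 3. First expand the last three terms using the ideal slacks, with the $a_j$ as parameters. For small $\eta$, they give every gate other than the main gates a flux of at least $\eta^4/2$. They also leave an affine function of $a$ with coefficients $O(\eta^2)$.

By Lemma 7, this function plus $\Phi_0$ is monotone, and its fluxes on the main gates stay bounded away from 0 as $\eta\to0$. Passing to the actual slacks changes all fluxes by $O(\eta^5)$. So $\Phi$ is strictly monotone. Its slope in $\lambda$ is at least $\eta-O(\eta^2)>0$ in every state.

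Lemma 3 now gives a linear program over a cube, which we maximize.

**Choice of $\eta$.** Every determinant, flux, slope and margin whose sign we use is a rational function of $\eta$. By Cramer's rule, its degree and coefficient lengths are polynomial in the length of the data. By Cauchy's root bound, all these signs are constant on an interval $(0,\eta_0]$, where $\eta_0$ has polynomial length. Take $\eta=\eta_0$. We may thus determine signs by letting $\eta\to0$.

Finally, perturb the objective lexicographically so that vertex values become distinct and no strict comparison changes. This also costs only polynomial length.

Random-Edge is then the jump chain of a run of the actual system with $\lambda=\lambda(z)$. If some main gate is on, then as $\eta\to0$ the actual solution tends to the *ideal solution*, namely the solution of the ideal system with $\Phi_0=0$. So every strict preference in the ideal solution is obeyed. In particular, while its ideal unit is positive, a memory or lane performs a run as if $u=1$.

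### 4.3 The rounds

Round $k$ starts at time $t_k$ and ends when $R_{k+1}$ turns on. Put $t_{-1}=t_0=t_1=0$. We maintain the following invariant at time $t_k$, for $1\le k<2^n-2$.

- **(I1)** $R_k$ is on. $R_{k+1}$ and $R_{k+2}$ are off.
- **(I2)** For $j=k-1,k,k+1$, the memory of $R_j$ was in state $z(x^j)$ at time $t_{j-1}$ and has had positive ideal unit since.
- **(I3)** In $R_{k-1}$ and $R_k$, the timers are finished and the readouts are *correct*: they select the option 1 exactly where the stored codeword has a 1. The guard of $R_k$ is finished.
- **(I4)** The timer of $R_{k+1}$ and the guard of $R_{k+2}$ are fresh. The guard of $R_{k+1}$ is finished, or has run from the fresh state for time at least $90n$.

Start at any vertex satisfying this for $k=1$. A *failure* is any of the following:

- a memory violates the conclusion of (M3) within time $400n$ of its start, while its unit has stayed positive;
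- a timer's running time falls outside $[90n,110n]$, or a guard's falls outside $[190n,210n]$;
- one of the waits in Steps 2–4 below exceeds $4n$.

Each concerns a process started at a stopping time, which we follow only until the first failure. By (M3), Chernoff's bound and (3), each has conditional probability $e^{-\Omega(n)}$. There are $O(1)$ such processes per round. Assume now that no failure occurs.

**Step 1: the ideal solution.** While (I1) and (I3) hold, the ideal solution has $\lambda=k-1$ and these values:

| register | $a$ | $u$ | $u'$ | activity in round $k$ |
|---|---|---|---|---|
| $R_{k-1}$ | 0 | 1/4 | 0 | turns off; its guard is reset |
| $R_k$ | 1 | 1 | 1 | stays on |
| $R_{k+1}$ | 0 | 1/4 | 1/4 | waits for its lanes |
| $R_{k+2}$ | 0 | 0 | 1/4 | its memory and timer are loaded |

Indeed, these values make $\Phi_0$ and the on-slack of $R_k$ vanish. They also make both main slacks of $R_{k-1}$ vanish, whatever the state of its guard.

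The gates named in (I3) and the main gate of $R_k$ have positive margins, so they do not move.

Readouts are nonnegative, so $\ell(y^{(j)})<2^n$. A running, unfinished lane with unit $\frac14$ outputs $2^{n+1}$. Hence $R_{k+2}$ stays off while its guard runs, and $R_{k+1}$ stays off while either of its lanes runs.

So the round lasts at least $90n$. The table is valid until the round ends or time $190n$ has elapsed.

**Step 2: $R_{k-1}$ turns off.** Its main gate is tied in the ideal solution, so we examine the actual one. Put $\theta=\eta(2^n-k+1)>0$. The equation $\Phi=0$ and the on-equation of $R_k$ give
$$a_{k-1}+a_k=1-\theta+O(\eta^2),\qquad a_k=k-\lambda+O(\eta^5).$$
Also $u'_{k-1}=a_{k-1}$, so $G_{k-1}=P'a_{k-1}+O(\eta^5)$ for some $P'\ge0$. The on-slack of $R_{k-1}$ therefore equals
$$(2+P')a_{k-1}+\theta+O(\eta^2).$$
If the gate is on, this expression is zero, so its margin $a_{k-1}$ is negative. If it is off, its margin is $\theta+O(\eta^2)>0$. Thus it is off by time $t_k+4n$, and it stays off for the rest of the round.

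**Step 3: loading.** The readouts of $R_{k+1}$ compare 1 with a number that is either 0 or greater than 1. They prefer the correct positions and reach them by $t_k+4n$. By $t_k+8n$, the incrementer of $R_{k+2}$ has settled, with ideal output $x^{k+2}$.

All registers except $R_k$ are now off. So $u_{k+2}=u'_{k-1}=0$ holds *exactly* in the actual system.

Consider the memory and timer of $R_{k+2}$ and the guard of $R_{k-1}$. By homogeneity, their margins divided by $\eta^5$ tend to the margins in the definition of loading. The targets are $z(x^{k+2})$ for the memory and the fresh state for the two lanes. They reach these targets by $t_k+12n$ and keep them until the round ends.

**Step 4: the round ends.** Both lanes of $R_{k+1}$ are finished by $t_k+120n$. Once they are, its main gate has ideal margin $(k-1)-(k+1)=-2$. So it turns on by $t_k+124n$, well before the guard of $R_{k+2}$ finishes.

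At that moment (I1)–(I4) hold for $k+1$. Each loaded memory is needed for three rounds, which take at most $372n<400n$. So (M3) covers its entire use.

By a union bound, for a small constant $c'>0$ the first $2^{c'n}$ rounds contain no failure with probability $1-2^{-\Omega(n)}$. Each round contains a pivot. ∎

## 5. The Klee–Minty chain stays busy

For $z\in\{0,1\}^s$, call site $j$ *active* if $z_1+\dots+z_j$ is odd. In the *Klee–Minty chain*, each active site flips its bit $z_j$ at rate 1. This toggles the activity of sites $j,\dots,s$. So the activity pattern is the chain studied in [BP].

**Lemma 8.** There is $\varepsilon>0$ such that, starting from $z=(1,\dots,1)$, with probability $1-e^{-\Omega(s)}$ at least $\varepsilon s$ sites are active at every time in $[0,\varepsilon s]$.

*Proof.* Let $N_p$ and $D_p$ count the ones and the active sites among the first $p$ sites. Both are 0 for $p\le0$. The first, third, fifth, … ones are active, so $N_p\le2D_p$. Put
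$$h_p=8^{-N_p}(D_p+1)^{-1/2},$$
and let $\mathcal L$ be the generator. If $N_p=0$ then $\mathcal Lh_p=0$. So fix $p$ with $N=N_p\ge1$, and write $D=D_p$.

If the $i$-th active site flips, at position $j\le p$, the new value of $D$ is
$$D'=(i-1)+(p-j)-(D-i).$$
Thus $D'+1\ge i$ and $D'+1\ge p-j-D$.

Give this site the weight $\sqrt{(D+1)/(D'+1)}$. Any $t$ active sites have total weight at most $2\sqrt{t(D+1)}\le3\sqrt{tD}$. Let $W$ be the total weight of the active ones. Flipping a zero raises $N$ by 1, and flipping a one lowers it by 1. Therefore
$$\mathcal Lh_p/h_p\le-D+\tfrac38D+8W.$$
In particular, $\mathcal Lh_p\le0$ if $W\le D/16$.

Set $A=48^2$, $K=A+64^2$ and $\beta=1/(2\cdot96^2)$. There are three cases.

*Case 1: $D\ge AN$.* Then $W\le3\sqrt{ND}\le D/16$.

*Case 2: $D<AN$, and the window $(p-KN,p]$ contains at most $\beta N$ ones.* The ones in the window contribute at most $3\sqrt{\beta ND}\le D/32$. For every other active one, $D'+1\ge64^2N$. These contribute at most $N\sqrt{2D/N}/64\le D/32$. Again $W\le D/16$.

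*Case 3: $D<AN$, and the window contains more than $\beta N$ ones.* Put $p'=p-KN$. Then $h_{p'}\ge8^{-(1-\beta)N}(AN)^{-1/2}$, so
$$\mathcal Lh_p\le D\,8^{1-N}\le8(AN)^{3/2}8^{-\beta N}h_{p'}.$$

Choose $\rho>1$ with $\rho^K<8^\beta$, and let $Z=\sum_{p=-\infty}^s\rho^ph_p$. In Case 3, the pair $(p',N)$ determines $p$. Hence
$$\mathcal LZ\le CZ,\qquad C=\sum_{N\ge1}8(AN)^{3/2}(\rho^K8^{-\beta})^N<\infty.$$
So $e^{-Ct}Z_t$ is a nonnegative supermartingale. Since $\rho<8$, we have $Z_0=O(1)$.

If $D_s<\varepsilon s$, then
$$Z\ge\rho^s8^{-2\varepsilon s}(s+1)^{-1/2}\ge\rho^{s/2}$$
for small $\varepsilon$ and large $s$. By the maximal inequality, this happens by time $\varepsilon s$ with probability $O(e^{C\varepsilon s}\rho^{-s/2})$. That is $e^{-\Omega(s)}$ for small $\varepsilon$. ∎

## 6. Two memories

### 6.1 Inference gates

A *literal* is a pair $\omega=(i,b)\in[m]\times\{0,1\}$. Given the stored codeword $x$, it is *true* if $x_i=b$ and *false* otherwise. In both memories, each literal has a nonnegative monotone form $E_\omega$, its *evidence*. We want $E_\omega>0$ exactly for the true literals.

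The output $p_i$ is $E_{(i,1)}$, scaled so that each of its positive values at $u=1$ exceeds 4. By Cramer's rule, the scale factor has length polynomial in the other data.

Both memories contain the following $O(n)$ gates. Fix $\omega=(i,b)$. Take a check containing $i$, and an assignment of parity $b$ to its other nine coordinates. This gives nine literals $\omega_1,\dots,\omega_9$. Build a chain of eight min-gates in which gate $t$ chooses between the preceding variable ($E_{\omega_1}$ if $t=1$) and $E_{\omega_{t+1}}$.

In every state, the last variable of the chain equals one of its nine inputs. Let $I_\omega$ be the sum of the last variables of all $5\cdot2^8=1280$ chains for $\omega$.

In state $z(x)$, gate $t$ selects $E_{\omega_{t+1}}$ exactly when $\omega_{t+1}$ is false. This is an affine function of $x$.

**Lemma 9.**

1. In state $z(x)$, if $\omega$ is false, then $I_\omega$ is a sum of 1280 evidences of false literals.
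2. Consider any state, and let $\mu>0$ and $0<\gamma<1$. Suppose all true literals have $E_\omega\ge\mu$, apart from at most $\delta m$ exceptions, which have $E_\omega\ge\gamma I_\omega$. Then $E_\omega\ge\gamma^m\mu$ and $I_\omega\ge\gamma^m\mu$ for all true $\omega$.

*Proof.* Since $x$ satisfies the checks, every chain of a false literal has a false input. In state $z(x)$ the chain selects one. This proves part 1.

A true literal has, for each of its checks, a chain whose inputs are all true. So $I_\omega$ is at least the smallest evidence of the other true literals in that check. By Lemma 5, some check contains exactly one exceptional coordinate, whose true literal therefore has evidence at least $\gamma\mu$. Remove it from the exceptions and repeat, losing a factor $\gamma$ each time. This bounds all true $E_\omega$, and then all true $I_\omega$. ∎

### 6.2 A memory of linear size: proof of Theorem 1

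Choose $s=O(n)$ with $\varepsilon s\ge400n$. Put $J=\lceil4s/(\delta m)\rceil=O(1)$ and $\gamma=10^{-9}/J$.

**The oscillator.** Let $\rho_s=\gamma^{-m-2}$ and $\rho_{j-1}=2\rho_j^2$. Put $\alpha_0=u$ and $\beta_0=\rho_0u$. For $j=1,\dots,s$, let $\alpha_j$ be a min-gate with options $\alpha_{j-1}$ (for $z_j=0$) and $\beta_{j-1}$ (for $z_j=1$). Define the form
$$\beta_j=\frac{\alpha_{j-1}+\beta_{j-1}}{2\rho_j}.$$

For $u>0$ all these values are positive. We claim that
$$\alpha_j\ge\rho_j\beta_j\ \text{ if site $j$ is active},\qquad\beta_j\ge\rho_j\alpha_j\ \text{ otherwise}.$$
This holds for $j=0$, which counts as inactive. By induction, gate $j$ selects its larger option $H$ exactly when site $j$ is active. Its smaller option is at most $H/(2\rho_j^2)$, and $H/(2\rho_j)\le\beta_j\le H/\rho_j$. The claim follows.

So the oscillator runs the Klee–Minty chain. Put $e_0=\alpha_s$ and $e_1=\beta_s$. One of these always exceeds the other by a factor of at least $\gamma^{-m-2}$, and *every* switch in the oscillator reverses their order.

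**Storage.** For each literal $\omega$ and each *type* $\sigma\in\{0,1\}$, take $J$ min-gates with options $e_\sigma$ (*open*) and $\gamma I_\omega$ (*closed*). Let $E_\omega$ be the sum of these $2J$ variables.

In state $z(x)$, the storage gates of true literals are open, those of false literals are closed, and the oscillator is at $(1,\dots,1)$.

The whole memory is a positive network with input $u$. To see this, first weight the acyclic oscillator. Give all storage gates one much larger weight $\kappa$. Give gate $t$ of each chain the weight $4^t\cdot2J\kappa$. A closed option then evaluates to
$$\gamma\cdot1280\cdot4^8\cdot2J\kappa\le\kappa/4.$$
Lemma 4 gives (M1) and (M2). It remains to prove (M3).

**False literals.** In state $z(x)$, Lemma 9(1) shows that the largest false evidence is at most $2560J\gamma<1$ times itself. So it is 0. Evidence is monotone and nonnegative, so false evidence stays 0 forever.

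**True literals.** Let $X_\sigma$ count the true literals whose $J$ gates of type $\sigma$ are all closed. Initially $X_\sigma=0$. Stop the run when $X_0$ or $X_1$ exceeds $\delta m$, or when fewer than $\varepsilon s$ oscillator sites are active.

Before the stop, Lemma 9(2) applies with $\mu=e_0$ and with $\mu=e_1$. So every true literal has $E_\omega>0$ and
$$\gamma I_\omega\ge\gamma^{m+1}\max(e_0,e_1)>\min(e_0,e_1).$$
Thus, whenever $e_\sigma$ is the smaller output, all type-$\sigma$ gates of true literals prefer to be open.

Fix $\sigma$ and write $X=X_\sigma$. Let $V=2^X$ when $e_\sigma$ is the smaller output, and $V=2^{X+1}$ otherwise. We bound the drift of $V$ before the stop.

- Suppose $e_\sigma$ is larger. Then $X$ increases at rate at most $m$, and the oscillator halves $V$ at rate at least $\varepsilon s\ge2m$. The drift is at most 0.
- Suppose $e_\sigma$ is smaller. Then $X$ cannot increase, and it decreases at rate $JX$. The oscillator doubles $V$ at rate at most $s$. The drift is at most $(s-JX/2)2^X\le s2^{\delta m/2}$.

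So the stopped process has $\mathbb EV\le2+400ns2^{\delta m/2}$ at time $400n$. By Markov's inequality, the probability that it has stopped because $X_\sigma>\delta m$ is $e^{-\Omega(n)}$. Lemma 8 gives the same bound for a stop caused by the oscillator. This proves (M3).

The memory has $O(n)$ gates and data of length $2^{O(n)}$. Apply Proposition 6 with $n=\Theta(d)$, chosen so that the dimension is at most $d$. To reach dimension exactly $d$, take a product with intervals, extend the objective generically, and start the new coordinates at their optimal endpoints. This proves Theorem 1. ∎

### 6.3 A memory with short coefficients: proof of Theorem 2

Take the program of Theorem 1 in a dimension $d_0=O(\log n)$ with $2^{cd_0}\ge n^2$. Its length is $2^{O(d_0)}=\mathrm{poly}(n)$.

Write its polytope in slack coordinates as $\{\xi\in\mathbb R_{\ge0}^{2d_0}:B\xi=w\}$, where $B$ has $d_0$ rows. Label the coordinates so that $\xi_{i,b}>0$ at vertex $z$ exactly when $z_i=b$. The gap to the optimal value is a linear function $q\cdot\xi$.

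A *cell* is the homogeneous system with variables $v\in\mathbb R^{d_0}$ and slacks
$$r_{i,b}=q_{i,b}u-B_{i,b}\cdot v,$$
where $B_{i,b}$ is the corresponding column of $B$. Its output is $o=w\cdot v$. If $\xi$ is the vertex labelled $z$, then
$$o=u\,(q\cdot\xi)-\sum_i\xi_{i,z_i}r_{i,z_i}.$$
So $o$ is strictly monotone, and its value is $u$ times the gap. By (2), a cell with $u>0$ performs Random-Edge in continuous time, without ties.

The expected number of switches by time $400n$ is at most $400nd_0=o(n^2)$. Hence a cell started at the hard vertex of Theorem 1 keeps a positive output until then with probability $1-o(1)$.

A cell is loadable in $d_0$ layers of one gate each. Indeed, during loading the value of $o$ is $\sum_i\kappa_i\xi_{i,1-z_i^*}$. Take $\kappa_i=\tau^i$, where $d_0\tau$ is less than the ratio of the smallest to the largest positive vertex coordinate. If gates $1,\dots,i-1$ are on target, then putting gate $i$ on target strictly lowers this sum. By (2), gate $i$ prefers its target.

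Now give each literal its own cell, with output $o_\omega$, and define
$$E_\omega=o_\omega+\gamma I_\omega,\qquad\gamma=10^{-9}.$$
In state $z(x)$, the cells of true literals are at the hard vertex, and those of false literals are at the optimum. This is affine in $x$.

With weight $4^t$ on gate $t$ of each chain, the inference gates form a positive network over the cells. Lemma 4 gives (M1) and (M2).

False evidence starts at 0 by Lemma 9(1), and stays 0 by monotonicity. The $m$ true cells run independently. So the probability that more than $\delta m$ of them reach the optimum by time $400n$ is at most
$$2^m\,o(1)^{\delta m}=e^{-\Omega(n)}.$$
Outside this event, Lemma 9(2) keeps all true evidence positive. This proves (M3).

This memory has $O(n\log n)$ gates and data of polynomial length. Proposition 6 with $n=\Theta(d/\log d)$, padded as before, proves Theorem 2. ∎
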